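\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\w}{\omega}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}
\title[Definite four-manifolds]{Self-dual connections and the Yamabe\\[2pt]
invariant of definite four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We compute the Yamabe invariant of the connected sum of $n \# \CP^2$
with any closed oriented four-manifold of positive isotropic curvature
whose fundamental group has torsion. For every $n$ the value is
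$8\pi\sqrt{6/m}$, where $m$ is the largest order of a finite subgroup
of the fundamental group. This gives exact positive Yamabe invariants for
four-manifolds of arbitrarily large signature, including all blow-ups of
Hopf surfaces with torsion. The main tool is a sharp pointwise inequality
for the potential of a harmonic spinor. In contrast to the usual
spin$^c$ estimates, its constant does not depend on the second Betti number.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Yamabe invariant of a closed manifold, introduced by Kobayashi
\cite{Kobayashi} and Schoen \cite{Schoen}, is
\begin{align*}
\sigma(M) = \sup_{[g]} Y(M,[g]),
\end{align*}
where $Y(M,[g])$ is the infimum of the normalized total scalar curvature
over the conformal class. In dimension four,
$\sigma(M) \leq Y(S^4,[g_S]) = 8\pi\sqrt{6}$. Seiberg-Witten theory has
determined many non-positive values \cite{LeBrunKodaira}, but positive
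values have been much harder to find. LeBrun proved that
$\sigma(\CP^2) = 12\pi\sqrt{2}$ \cite{LeBrunCP2}. Gursky and LeBrun
\cite{GL} gave a second proof using the spin$^c$ Dirac operator, showed
that summands $S^1 \times S^3$ do not change this value, and obtained
\begin{align}
\label{GLest}
12\pi\sqrt{2} \leq \sigma(n \# \CP^2) \leq 4\pi\sqrt{2n+16}.
\end{align}
The upper estimate is no better than that of the sphere once $n \geq 4$.
The reason is that each $\CP^2$ summand forces curvature on the spin$^c$
line bundle, and all of this curvature enters the Weitzenb\"ock formula.

In special conformal classes one can do better. Viaclovsky \cite{V}
showed that LeBrun's self-dual metrics on $n \# \CP^2$ \cite{LeBrunJDG}
satisfy $Y \leq 12\pi\sqrt{2}$ for all $n$, because each additional
monopole point only improves his test function. The question we take up
is whether $\CP^2$ summands can also be made harmless for
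{\em{arbitrary}} metrics.

\subsection{Connected sums with $n \# \CP^2$}
Let $\Gamma \subset {\rm{SO}}(4)$ be a finite group acting freely on
$S^3$. We call the mapping torus of an orientation-preserving isometry of
$S^3/\Gamma$ a {\em{spherical mapping torus of order}} $|\Gamma|$.
The simplest example is $S^1 \times S^3/\Gamma$.

\begin{theorem}
\label{main}
Let $N_1, \dots, N_\ell$ be spherical mapping tori, with any
orientations, and assume that the largest of their orders is $m \geq 2$.
Then for every $n \geq 0$,
\begin{align}
\label{value}
\sigma\big( N_1 \# \cdots \# N_\ell \# (n \# \CP^2) \big)
= \frac{8\pi\sqrt{6}}{\sqrt{m}},
\end{align}
and no conformal class attains this value. Furthermore, the strict
inequality $Y(M,[g]) < 8\pi\sqrt{6}/\sqrt{m}$ holds for every metric on
$M = N_1 \# \cdots \# N_\ell \# Z$, where $Z$ is any closed simply
connected four-manifold with positive definite intersection form.
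\end{theorem}

The number in \eqref{value} is the orbifold Yamabe constant of the round
$S^4/\Gamma$ with $|\Gamma| = m$, and $m$ is the largest order of a finite
subgroup of the fundamental group. By Chen-Tang-Zhu \cite{CTZ}, a closed
oriented four-manifold of positive isotropic curvature is a connected sum
of copies of $S^4$ and free quotients of $S^3 \times \RR$. An
orientation-preserving isometry of $S^3 \times \RR$ which reverses the
line has a fixed point, so these quotients are spherical mapping tori.
Theorem \ref{main} therefore covers the manifolds described in the
abstract. We know of no earlier computation of a positive Yamabe
invariant for four-manifolds of large signature.

Hopf surfaces are diffeomorphic to spherical mapping tori \cite{Kato}, and
$\sigma$ does not depend on the orientation. This gives the following.

\begin{corollary}
\label{hopf}
Let $H$ be a Hopf surface such that the torsion subgroup of $\pi_1(H)$
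has order $m \geq 2$. Then the blow-up of $H$ at any number of points has
Yamabe invariant $8\pi\sqrt{6}/\sqrt{m}$.
\end{corollary}

Invariance under blowing up is known for surfaces of non-negative Kodaira
dimension \cite{LeBrunKodaira, AL}. It fails for primary Hopf surfaces,
where one blow-up lowers the invariant from $8\pi\sqrt6$ to
$12\pi\sqrt2$ \cite{GL}.

\subsection{A spinorial test function}
Write $L = -6\Delta + R$ for the conformal Laplacian, and
$Q(u) = \int (6|\nabla u|^2 + Ru^2)\, dV$ for its quadratic form.

\begin{definition}{\em
A {\em{self-dual Dirac bundle}} on an oriented Riemannian four-manifold is
a bundle $W^{\pm} = S^{\pm} \otimes E$. Here $S^\pm$ are the spinor bundles
of a spin$^c$ structure and $E$ is a Hermitian vector bundle. The
determinant line of $S^\pm$ and the bundle $E$ carry unitary connections
whose curvatures are self-dual and bounded.}
\end{definition}

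The next theorem is the main analytic result. No self-duality is assumed
of the metric.

\begin{theorem}
\label{ineq}
Let $(X,g)$ be a connected Riemannian cover, finite or infinite, of a
closed oriented four-manifold with $R > 0$. Let $W^\pm$ be a self-dual
Dirac bundle on $X$, and assume that the space of $L^2$ harmonic sections
of $W^+$ is spanned by a single section $\psi \not\equiv 0$. Let
$f \in H^1(X)$ be the solution of $Lf = |\psi|^2$. Then
\begin{align}
\label{pointwise}
Q(f) \cdot Lf \leq 384 \pi^2 f^3
\end{align}
at every point of $X$. Consequently,
\begin{align}
\label{quotient}
Q(f) \leq 8\pi\sqrt{6}\, \Vert f \Vert_{L^4}^2.
\end{align}
\end{theorem}

Equality holds for the standard instanton on $S^4$. Of course, local
bubbles also provide test functions at the level of the sphere. The
advantage of $f$ is that it is determined by the Dirac bundle, so it
inherits all symmetries of that bundle. The proof uses the Weitzenb\"ock
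formula only on $W^-$, where self-dual curvature does not act. It is
therefore insensitive to the size of the curvature, which in our
application is not even square integrable. To prove Theorem \ref{main},
we apply \eqref{quotient} on the universal cover, to a charge one instanton
invariant under a group of order $m$.

We emphasize that we do not determine $\sigma(n \# \CP^2)$ itself. When
there is no torsion, our argument recovers only the bound of the sphere,
see Section \ref{questions}.

\subsection{Related work}
The closest earlier result is \cite{GL}, and the case $n = 0$ of Theorem
\ref{main} is also within reach of Weitzenb\"ock estimates of the type used
there and in \cite{GKS}. The new difficulty is independence of $n$.
In dimension three, the Yamabe invariant of $\mathbb{RP}^3$ was computed by
Bray-Neves \cite{BN}, see also \cite{AN}. Lens spaces were treated recently in
\cite{Loren, MWYZ}, where an invariant test function is obtained from a
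fixed point of a Poincar\'e-Einstein filling. We borrow this outline, with
Donaldson's instanton moduli space \cite{Donaldson} in the role of the
filling. Arcs of invariant instantons joining two fixed points were studied
by Furuta \cite{Furuta}, following Fintushel-Stern \cite{FS}. The proof of
Theorem \ref{ineq} uses an asymptotically constant spinor on a scalar-flat
manifold, as in Witten's proof of the positive mass theorem \cite{Witten}.
On flat $\RR^4$, the potential of $|\psi|^2$ appears in the ADHM
construction \cite{CG}.

\section{The Yamabe invariant}
\label{YI}

We use the analyst's Laplacian. In dimension four,
\begin{align*}
Y(M,[g]) = \inf_{0 \neq u \in H^1(M)} \frac{Q(u)}{\Vert u \Vert_{L^4}^2}.
\end{align*}
If $\hat{g} = w^2 g$, then
\begin{align}
\label{confL}
\hat{L}(u/w) = w^{-3} Lu,
\end{align}
and $\hat{Q}(u/w) = Q(u)$ for compactly supported $u$.

\subsection{Coverings}
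We need a version of Aubin's lemma which allows infinite covers, compare
\cite{AN}.

\begin{lemma}
\label{cover}
Let $\pi : M' \rightarrow M$ be a Riemannian covering, with at least two
sheets, of a closed four-manifold with $R > 0$. If $u \in H^1(M')$ is smooth
and positive, then $Y(M,[g]) < Q(u)/\Vert u \Vert_{L^4}^2$.
\end{lemma}
\begin{proof}
Define $v \geq 0$ on $M$ by $v(x)^2 = \sum_{\pi(y) = x} u(y)^2$. Apply the
Cauchy-Schwarz inequality to the partial sums over an evenly covered set and
pass to the limit. This shows that $v \in H^1(M)$ and
$|\nabla v|^2 \leq \sum |\nabla u|^2$. Hence $Q(v) \leq Q(u)$. Since $u>0$
and there are at least two sheets, $v^4 > \sum u^4$, so
$\Vert v \Vert_{L^4} > \Vert u \Vert_{L^4}$.
\end{proof}

\subsection{Lower estimate}
The lower bound in Theorem \ref{main} is standard, and we include the proof.

\begin{proposition}
\label{lower}
For $M = N_1 \# \cdots \# N_\ell \# (n \# \CP^2)$ as in Theorem \ref{main},
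we have $\sigma(M) \geq 8\pi\sqrt{6}/\sqrt{m}$.
\end{proposition}
\begin{proof}
The cylinder $S^3 \times \RR$ is conformal to an open subset of $S^4$. By
lifting, every compactly supported function on $S^3/\Gamma \times \RR$ satisfies
\begin{align}
\label{cyl}
Q(u) \geq 8\pi\sqrt{6}\, |\Gamma|^{-1/2} \Vert u \Vert_{L^4}^2.
\end{align}
Give a spherical mapping torus $N$ with fiber $S^3/\Gamma$ the local product
metric with base of length $T$, and let $\Vert u \Vert_{L^4} = 1$. There is a
slab of unit length on which $\int u^4 \leq C/T$, and thus
$\int u^2 \leq C T^{-1/2}$. Choose $\eta_1^2 + \eta_2^2 = 1$ with bounded
gradients, where $\eta_2$ is supported in the slab and $\eta_1$ vanishes near
its middle fiber. Then
\begin{align*}
Q(u) = Q(\eta_1 u) + Q(\eta_2 u)
- 6 \int (|\nabla \eta_1|^2 + |\nabla \eta_2|^2) u^2
\geq Q(\eta_1 u) - CT^{-1/2}.
\end{align*}
Applying \eqref{cyl} to $\eta_1 u$ and letting $T \rightarrow \infty$ gives
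$\sigma(N) \geq 8\pi\sqrt{6}\,|\Gamma|^{-1/2}$. Since $m \geq 2$, we also have
$\sigma(\CP^2) = 12\pi\sqrt{2} > 8\pi\sqrt{6}/\sqrt{m}$. The result now follows
from Kobayashi's inequality
$\sigma(M_1 \# M_2) \geq \min\{\sigma(M_1), \sigma(M_2)\}$, valid when both
invariants are positive \cite{Kobayashi}.
\end{proof}

\section{The potential of a harmonic spinor}
\label{potential}

Throughout this section, $X$, $W^\pm$ and $\psi$ are as in Theorem
\ref{ineq}. Thus $X$ is complete with bounded geometry, and
$R \geq R_0 > 0$. Conditions at infinity are void if $X$ is compact.

Self-dual two-forms act trivially on $S^-$, so the Dirac operator satisfies
\begin{align}
\label{weitz}
D^2 = \nabla^* \nabla + \tfrac{1}{4} R \quad \mbox{on } W^-.
\end{align}
It follows that $D : H^1(W^-) \rightarrow L^2(W^+)$ is injective with closed
range. By completeness, the range is the orthogonal complement of $\psi$.
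For $\hat{g} = w^2 g$, we keep the connections on $E$ and the determinant line
fixed and identify the spinor bundles isometrically. Then
\begin{align}
\label{confD}
\hat{D}(w^{-3/2} \phi) = w^{-5/2} D\phi.
\end{align}
Self-duality is conformally invariant, so \eqref{weitz} also holds for
$\hat{g}$.

Since the curvature is bounded, $\Delta |\psi| \geq -C|\psi|$ weakly. By the
mean value inequality, $\psi$ is bounded and tends to zero at infinity. In
particular $|\psi|^2 \in L^2$, so $f$ exists. It is smooth and positive, tends
to zero at infinity, and satisfies
\begin{align}
\label{Qf}
Q(f) = \int_X f |\psi|^2 dV.
\end{align}

Inequality \eqref{pointwise} is trivial at a zero of $\psi$. So fix
$p \in X$ with $\psi(p) \neq 0$, and let $r$ be the distance to $p$. Let
$\w > 0$ be the Green's function which decays at infinity, normalized by
\begin{align}
\label{green}
L \w = 24\pi^2 \delta_p, \qquad \lim_{r \rightarrow 0} r^2 \w = 1.
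\end{align}
Then
\begin{align}
\label{rep}
\int_X \w |\psi|^2 dV = 24\pi^2 f(p).
\end{align}
We will use the maximum principle in the following form.

\begin{lemma}
\label{maxp}
Let $u$ be continuous on $X \setminus \{p\}$, with $Lu \leq 0$ weakly. If $u$
tends to zero at infinity and $u/\w \rightarrow b$ at $p$, then $u \leq b\,\w$.
\end{lemma}
\begin{proof}
For $\epsilon > 0$, the subsolution $u - (b+\epsilon)\w$ is negative near $p$
and tends to zero at infinity. Since $R > 0$, it has no positive maximum.
\end{proof}

\subsection{An auxiliary spinor}
The next lemma is the only place where we use that the space of harmonic
spinors is one-dimensional.

\begin{lemma}
\label{zeta}
There is a smooth section $\zeta$ of $W^-$ over $X \setminus \{p\}$, lying in
$H^1$ outside every neighborhood of $p$, such that
\begin{align}
\label{zetaeq}
D\zeta = \w \psi, \qquad
\lim_{r \rightarrow 0} \w^{-3/2} |\zeta| = a, \quad \mbox{where }
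a = \frac{12 f(p)}{|\psi(p)|}.
\end{align}
\end{lemma}
\begin{proof}
Consider the distributional section
\begin{align*}
T = \w \psi - \lambda\, \psi(p)\, \delta_p, \qquad
\lambda = \frac{24\pi^2 f(p)}{|\psi(p)|^2}.
\end{align*}
By \eqref{rep}, the pairing of $T$ with $\psi$ is zero. Near $p$, the operator
$D$ has a fundamental solution whose leading term is the Euclidean one, which
is Clifford multiplication by $-x/(2\pi^2 |x|^4)$. Apply it to $T$ near $p$ and
cut off. This gives a compactly supported section $\zeta_0$, smooth away from
$p$, such that $T - D\zeta_0$ is smooth. The term $\w\psi = O(r^{-2})$
contributes $O(r^{-1})$ to $\zeta_0$, so
\begin{align*}
\lim_{r \rightarrow 0} r^3 |\zeta_0| = \frac{\lambda |\psi(p)|}{2\pi^2} = a.
\end{align*}
The section $T - D\zeta_0$ is in $L^2$. It is orthogonal to $\psi$, because
$D\psi = 0$ and $\zeta_0$ has compact support. Hence it equals $D\zeta_1$ for
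a smooth $\zeta_1 \in H^1(W^-)$, and we take $\zeta = \zeta_0 + \zeta_1$.
\end{proof}

If $X$ is noncompact, we must compare the decay of $\zeta$ with that of $\w$.

\begin{lemma}
\label{decay}
The function $\w^{-1/2}|\zeta|$ is square integrable outside every
neighborhood of $p$.
\end{lemma}
\begin{proof}
Let $w = \w + \epsilon$ with $\epsilon > 0$. The metric $\hat{g} = w^2 g$ on
$X \setminus \{p\}$ has $\hat{R} = \epsilon R w^{-3} > 0$. Let $\phi$ be a
section of $W^-$ with compact support in $X \setminus \{p\}$, and put
$\hat\phi = w^{-3/2}\phi$. From \eqref{confD}, \eqref{weitz} and Kato's
inequality,
\begin{align*}
\int w^{-1} |D\phi|^2 dV
&= \int \Big( |\hat\nabla \hat\phi|^2 + \tfrac14 \hat{R} |\hat\phi|^2 \Big) d\hat{V}
\geq \tfrac16 \hat{Q}(|\hat\phi|) \\
&= \tfrac16 Q(w^{-1/2}|\phi|)
\geq \frac{R_0}{6} \int w^{-1} |\phi|^2 dV.
\end{align*}
Since $w^{-1}$ is bounded, the inequality between the two ends extends to
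$H^1$ sections which vanish near $p$. Apply it to $\phi = \eta\zeta$, where
$\eta$ vanishes near $p$ and equals $1$ outside a small ball. Outside this
ball, $w^{-1}|D\phi|^2 \leq \w|\psi|^2$. By \eqref{rep}, the left side is
bounded independently of $\epsilon$. Let $\epsilon \rightarrow 0$.
\end{proof}

\subsection{Upper and lower estimates}
We first bound $\zeta$ from above.

\begin{proposition}
\label{upper}
On $X \setminus \{p\}$,
\begin{align}
\label{upperest}
\w^{-2} |\zeta|^2 + 3f \leq a^2 \w.
\end{align}
\end{proposition}
\begin{proof}
The metric $\hat{g} = \w^2 g$ is scalar-flat. Put $\xi = \w^{-3/2}\zeta$ and
$\hat\psi = \w^{-3/2}\psi$. By \eqref{confD} and \eqref{zetaeq},
\begin{align*}
\hat{D}\xi = \hat\psi, \qquad \hat{D}\hat\psi = 0.
\end{align*}
Thus \eqref{weitz} gives $\hat\nabla^*\hat\nabla \xi = 0$.

By Kato's inequality, $|\xi|$ is subharmonic for $\hat{g}$. So by
\eqref{confL}, the function $v = \w|\xi| = \w^{-1/2}|\zeta|$ satisfies
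$Lv \leq 0$ weakly. Lemma \ref{decay} and the mean value inequality show that
$v$ tends to zero at infinity. Lemma \ref{maxp} then yields $|\xi| \leq a$.

Next, $|\hat{D}\xi|^2 \leq 4|\hat\nabla\xi|^2$, so
\begin{align*}
\hat{L} |\xi|^2 = -12 |\hat\nabla \xi|^2 \leq -3|\hat\psi|^2
= -3\w^{-3}|\psi|^2.
\end{align*}
By \eqref{confL}, this says that $L(\w|\xi|^2) \leq -3|\psi|^2 = -3Lf$. Hence
$u = \w|\xi|^2 + 3f$ satisfies $Lu \leq 0$. It tends to zero at infinity since
$|\xi|$ is bounded, and $u/\w \rightarrow a^2$ at $p$. A second application of
Lemma \ref{maxp} gives \eqref{upperest}.
\end{proof}

On the other hand, the equation $D\zeta = \w\psi$ prevents $\zeta$ from being
small.

\begin{proposition}
\label{lowerz}
We have
\begin{align}
\label{lowerest}
\int_X \w^{-2}|\zeta|^2 |\psi|^2 dV \geq 6\, Q(f).
\end{align}
\end{proposition}
\begin{proof}
Denote the integral by $B$. It is finite by \eqref{upperest} and \eqref{rep}.
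For a real function $\varphi \in C_c^\infty(X \setminus \{p\})$, the equation
$D\psi = 0$ gives
\begin{align*}
\int \varphi |\psi|^2 dV
= \int \Big\langle \frac{\varphi}{\w} D\zeta, \psi \Big\rangle dV
= -\int \Big\langle \nabla \Big(\frac{\varphi}{\w}\Big) \cdot \zeta, \psi \Big\rangle dV.
\end{align*}
Since $\w^2 g$ is scalar-flat,
$6\int \w^2 |\nabla(\varphi/\w)|^2 dV = Q(\varphi)$. By the Cauchy-Schwarz
inequality,
\begin{align*}
\Big( \int \varphi |\psi|^2 dV \Big)^2 \leq \tfrac16\, Q(\varphi)\, B.
\end{align*}
A point has zero capacity, so we may let $\varphi \rightarrow f$ in $H^1(X)$.
Using \eqref{Qf}, we obtain $Q(f)^2 \leq \frac16 Q(f) B$.
\end{proof}

\subsection{Proof of Theorem \ref{ineq}}
Multiply \eqref{upperest} by $|\psi|^2$ and integrate. From \eqref{lowerest},
\eqref{Qf} and \eqref{rep},
\begin{align*}
6\,Q(f) + 3\,Q(f) \leq 24\pi^2 a^2 f(p)
= 24 \cdot 144\, \pi^2 \frac{f(p)^3}{|\psi(p)|^2}.
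\end{align*}
Since $24 \cdot 144/9 = 384$, this is \eqref{pointwise} at $p$. Multiplying
\eqref{pointwise} by $f$ and integrating gives
$Q(f)^2 \leq 384\pi^2 \int f^4 dV$, which is \eqref{quotient}. \qed

\begin{remark}
\label{examples}{\em
For the standard instanton on the unit sphere, $|\psi|$ is constant. If
$|\psi|^2 = 12$, then $f = 1$ and $Q(f) = 32\pi^2$, so \eqref{pointwise} is an
equality. For the Fubini-Study metric with $R = 24$ and its parallel spin$^c$
spinor, we may take $f = 1$, and then $Q(f) \cdot Lf = 288\pi^2$.}
\end{remark}

\section{Invariant instantons}
\label{instantons}

For the rest of the proof, let $M = Z \# N_1 \# \cdots \# N_\ell$, where $Z$ is
closed, simply connected and positive definite. We allow $Z = S^4$. Number the
summands so that the fiber of $N_1$ is $S^3/\Gamma$ with
$|\Gamma| = m \geq 2$. Fix a metric $g$ on $M$, and let $(X,g)$ be the
universal cover.

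An {\em{instanton}} will mean a self-dual ${\rm{SU}}(2)$ connection. Its
{\em{charge}} on a set $U$ is
\begin{align*}
\int_U {\rm{ch}}_2(A) = \frac{1}{8\pi^2} \int_U |F_A|^2 dV.
\end{align*}

\subsection{The universal cover}
Attach each $N_i$ directly to $Z$. Cut $M$ along the $\ell$ connected sum
spheres, and along one fiber of each $N_i$ disjoint from them. By van Kampen's
theorem, the fundamental groups of all the resulting parts inject into
$\pi_1(M)$. So the cuts lift to disjoint $3$-spheres, which divide $X$ into
compact simply connected {\em{pieces}}, and the dual graph is a tree. Each piece
is a copy of $Z$ or of $S^3 \times [0,1]$ with finitely many balls removed.
There are finitely many pieces up to deck transformations.

Let $\Sigma$ be a lift of the fiber of $N_1$, and identify its stabilizer with
$\Gamma$. It lies in a copy of $S^3 \times \RR$ with a discrete family of balls
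removed. The group $\Gamma$ acts linearly on the factor $S^3$, and permutes these
balls freely. It therefore acts freely on the set of pieces not belonging to
this copy of $S^3 \times \RR$.

Let $K_j$ be the union of the pieces within distance $j$ of $\Sigma$ in the tree.
The sets $K_j$ are $\Gamma$-invariant and exhaust $X$. Two boundary spheres of
$K_j$ are invariant, and the others are permuted freely. Capping them all
equivariantly with balls, we obtain a closed simply connected manifold $X_j$
with the following properties.
\begin{itemize}
\item[(i)] The group $\Gamma$ fixes two points $p_-$ and $p_+$, and acts freely
elsewhere. The sphere $\Sigma$ divides $X_j$ into two parts $X_j^\pm$, with
$p_\pm \in X_j^\pm$.
\item[(ii)] The intersection form of $X_j$ is an orthogonal sum of copies of
that of $Z$, and $\Gamma$ permutes the copies freely.
\end{itemize}

\subsection{An arc of instantons}
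Let $\M$ be the moduli space of charge one instantons on $X_j$, for a
$\Gamma$-invariant metric. The group $\Gamma$ acts on $\M$ by pull-back. We
recall three standard facts.
\begin{itemize}
\item[(a)] The reducible points of $\M$ correspond to the pairs
$\pm e \in H^2(X_j;\ZZ)$ with $e^2 = 1$.
\item[(b)] The center and scale of a concentrated instanton identify the
complement of a compact subset of $\M$ with $X_j \times (0,\lambda_0)$. As the
scale tends to zero, the charge density converges to the unit mass at the
center \cite{Donaldson, FU}. The center and scale are defined in terms of $|F_A|$
and the metric, so this identification is $\Gamma$-equivariant.
\item[(c)] For a dense set of metrics on an orbifold with isolated singular
points, the moduli spaces of locally irreducible self-dual ${\rm{SO}}(3)$
connections are manifolds. This is the generic metrics theorem of \cite{FU},
applied to orbifolds as in \cite{FS, Furuta}.
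\end{itemize}

\begin{lemma}
\label{arc}
For a dense set of $\Gamma$-invariant metrics on $X_j$, there is a fixed point
$[A] \in \M^\Gamma$ whose charge on $X_j^+$ is exactly $1/2$.
\end{lemma}
\begin{proof}
By (ii) and definiteness, a class with $e^2 = 1$ lies in a single copy of
$H^2(Z;\ZZ)$. Hence the pair $\pm e$ is not invariant. By (a), every point of
$\M^\Gamma$ is irreducible, and so locally irreducible since $X_j$ is simply
connected. For such a connection, the action of $\Gamma$ has a unique lift to
the adjoint bundle preserving the connection. Thus $\M^\Gamma$ is a disjoint
union of moduli spaces of locally irreducible connections on the orbifold
$X_j/\Gamma$. By (c), it is a manifold for a dense set of metrics, although its
components may have different dimensions.

By (b) and (i), outside a compact set $\M^\Gamma$ consists of the two arcs
$\{p_\pm\} \times (0,\lambda_0)$. The component containing the arc over $p_-$ is
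a noncompact one-dimensional manifold without boundary, and is closed in $\M$.
It has two ends, so its other end is the arc over $p_+$. Along this component,
the charge on $X_j^+$ varies continuously, with limits $0$ and $1$ at the two
ends.
\end{proof}

\subsection{Passing to the limit}
We first describe finite energy instantons on $X$ near infinity.

\begin{lemma}
\label{gauge}
Let $A$ be an instanton of finite charge on a bundle $E$ over $X$. Then
$|F_A| \rightarrow 0$ at infinity. There is a connection $A'$ on $E$, which is
the product connection in a trivialization outside a compact set, such that
$|A - A'| \rightarrow 0$ at infinity and
\begin{align}
\label{charge}
\int_X {\rm{ch}}_2(A) = \int_X {\rm{ch}}_2(A') \in \ZZ.
\end{align}
\end{lemma}
\begin{proof}
Enlarge each piece $P$ by collars to obtain simply connected open sets
$U_P \Subset U'_P$, compatibly with the deck transformations. The numbers
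$\epsilon_P = \Vert F_A \Vert_{L^2(U'_P)}$ are square summable. If $\epsilon_P$ is
small, there is a trivialization over $U_P$ whose connection form has
$C^1$-norm at most $C\epsilon_P$. This follows from Uhlenbeck's gauge fixing on
balls, elliptic regularity and simple connectivity, see
\cite[Sections 2.3 and 4.4]{DK}. The constants are uniform because there are
finitely many types of pieces.

On the collar shared by adjacent pieces $P$ and $P'$, the transition function is
within $C(\epsilon_P + \epsilon_{P'})$ of a constant in $C^2$. As the dual graph
is a tree, we can remove all of these constants by constant changes of the
trivializations, working outwards. Interpolating on each collar, we obtain a
trivialization outside a compact set whose connection form $\alpha$ satisfies
\begin{align*}
|\alpha| + |\nabla\alpha| \rightarrow 0 \mbox{ at infinity}, \qquad
\alpha, \nabla\alpha \in L^2.
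\end{align*}
Let $A'$ be obtained from $A$ by cutting off $\alpha$. The Chern-Simons
transgression form between $A$ and $A'$ is integrable, and so is its
differential. Stokes' theorem on the complete manifold $X$ gives the equality in
\eqref{charge}. The right side is an integer since, for large $j$, the bundle
with connection $A'$ on $K_j$ extends trivially over the caps of $X_j$.
\end{proof}

\begin{proposition}
\label{exist}
There is an instanton $A$ of charge one on $(X,g)$ such that $\gamma^*A$ is gauge
equivalent to $A$ for every $\gamma \in \Gamma$.
\end{proposition}
\begin{proof}
Choose invariant metrics $g_j$ on $X_j$ as in Lemma \ref{arc}, converging
smoothly to $g$ on compact subsets of $X$. Let $A_j$ be the corresponding
instantons. By Uhlenbeck's compactness theorem \cite[Section 4.4]{DK}, a
subsequence converges, modulo gauge, away from a finite subset of $X$. Each point
of this subset absorbs at least one unit of charge. The subset is
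$\Gamma$-invariant, and $\Gamma$ acts freely on $X$. Since $m \geq 2$ and the
total charge is one, the subset is empty.

Thus $A_j$ converges smoothly on compact sets to an instanton $A$ of charge at
most one. The gauge transformations carrying $\gamma^*A_j$ to $A_j$ subconverge,
so $\gamma^* A$ is gauge equivalent to $A$.

The Chern-Simons invariant of $A_j$ on $\Sigma$ is congruent modulo $\ZZ$ to the
charge on $X_j^+$, which is $1/2$. The same is then true of $A$. Since $\Sigma$ is
a $3$-sphere, $A$ cannot be flat. Its charge therefore lies in $(0,1]$, and it is
an integer by Lemma \ref{gauge}.
\end{proof}

\section{Completion of the proof}
\label{completion}

We keep the notation of Section \ref{instantons}, and assume from now on that
$R_g > 0$.

\subsection{The Dirac bundle}
Each $N_i$ is a bundle over the circle whose fiber is a rational homology
sphere, so $b_2(N_i) = 0$. The intersection form of $Z$ is diagonal by
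Donaldson's theorem \cite{Donaldson}. Let $e_1, \dots, e_n$ be an orthonormal
basis. There is a spin$^c$ structure on $M$ whose first Chern class $c$ equals
$e_1 + \dots + e_n$ modulo torsion. Give its determinant line a connection with
harmonic curvature. Since $b_-(M) = 0$, this curvature is self-dual.

Let $S^\pm$ denote the spinor bundles pulled back to $X$. Let $(E,A)$ be the
instanton of Proposition \ref{exist}. Its curvature is bounded by Lemma
\ref{gauge}, so $W^\pm = S^\pm \otimes E$ is a self-dual Dirac bundle.

\begin{lemma}
\label{index}
The space of $L^2$ harmonic sections of $W^+$ is one-dimensional.
\end{lemma}
\begin{proof}
Let $D_0$ be the spin$^c$ Dirac operator without the twist by $E$. On $M$, its
index is $(c^2 - \tau(M))/8 = 0$. On $X$, formula \eqref{weitz} shows that
$D_0 : H^1(S^-) \rightarrow L^2(S^+)$ is injective with closed range. By Atiyah's
$L^2$ index theorem \cite{Atiyah}, the $L^2$ kernel on $S^+$ has von Neumann
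dimension zero, and is therefore trivial. So $D_0$ is invertible on $X$.

Let $A'$ be as in Lemma \ref{gauge}. Outside a compact set, $D_{A'}$ agrees with
$D_0 \oplus D_0$. We apply the relative index theorem \cite{GromovLawson}, in the
form valid for operators which are invertible at infinity \cite{Anghel, Bunke}.
It states that if two such Dirac operators on complete manifolds agree outside
compact sets, then both are Fredholm, and their indices differ by the integral of
the difference of their index densities. Since $c_1(E) = 0$ as a form, we obtain
\begin{align*}
{\rm{ind}}\, D_{A'} = 2\, {\rm{ind}}\, D_0 + \int_X {\rm{ch}}_2(A') = 1.
\end{align*}
The difference $D_A - D_{A'}$ is a bundle map which tends to zero at infinity, so
it is compact from $H^1$ to $L^2$. Thus $D_A$ also has index one. By
\eqref{weitz}, it has no $L^2$ kernel on $W^-$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
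Let $[g]$ be any conformal class on $M$. If $Y(M,[g]) \leq 0$, the upper estimate
is clear. Otherwise we choose $g$ with $R_g > 0$, and let $\psi$ span the space in
Lemma \ref{index}.

The group $\Gamma$ acts on $S^\pm$ preserving the connection, since these bundles
are pulled back from $M$. By Proposition \ref{exist}, each $\gamma \in \Gamma$ also
lifts to a unitary automorphism of $E$ preserving $A$. The resulting automorphism
of $W^+$ carries $\psi$ to a harmonic section with the same $L^2$ norm, and hence
to a multiple of $\psi$ by a constant of modulus one. It follows that $|\psi|^2$
is $\Gamma$-invariant, and so is $f = L^{-1}|\psi|^2$.

Let $\bar{f}$ be the induced function on $X/\Gamma$. By Theorem \ref{ineq},
\begin{align*}
\frac{Q(\bar{f})}{\Vert \bar{f} \Vert_{L^4}^2}
= \frac{m^{-1} Q(f)}{m^{-1/2} \Vert f \Vert_{L^4}^2}
\leq \frac{8\pi\sqrt{6}}{\sqrt{m}}.
\end{align*}
The covering $X/\Gamma \rightarrow M$ has infinitely many sheets, so Lemma
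\ref{cover} gives
\begin{align*}
Y(M,[g]) < \frac{8\pi\sqrt{6}}{\sqrt{m}}.
\end{align*}
This proves the last statement of the theorem. Taking $Z = n \# \CP^2$ and
combining with Proposition \ref{lower}, we obtain \eqref{value}, and the supremum
is not attained. \qed

\section{Questions}
\label{questions}
Several problems remain open.
\begin{itemize}
\item Is $\sigma(n \# \CP^2) = 12\pi\sqrt{2}$ for every $n \geq 1$? In any
conformal class of positive type, the spin$^c$ structure with
$c = 3e_1 + e_2 + \dots + e_n$ gives a self-dual Dirac bundle of index one with
$E$ trivial of rank one. Theorem \ref{ineq} then yields
$Q(f)^2 \leq 384\pi^2 \int f^4$. It would suffice to lower this constant to
$288\pi^2$, which is the Fubini-Study value by Remark \ref{examples}. We have not
been able to do so.
\vspace{2mm}
\item Does \eqref{value} persist if summands $\CP^2$ of both orientations, or
summands $S^2 \times S^2$, are allowed? In that case the spin$^c$ curvature can in
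general no longer be chosen self-dual.
\vspace{2mm}
\item Does the upper estimate in Theorem \ref{main} hold for every closed oriented
$Z$ with $b_-(Z) = 0$? One would have to take the flat connections on $Z$ into
account in Lemma \ref{arc}.
\end{itemize}

\begin{thebibliography}{MWYZ}

\bibitem[AN]{AN} K. Akutagawa and A. Neves, \emph{3-manifolds with Yamabe invariant greater than that of $\mathbb{RP}^3$}, J. Differential Geom. \textbf{75} (2007).

\bibitem[AL]{AL} M. Albanese and C. LeBrun, \emph{Kodaira dimension and the Yamabe problem, II}, Comm. Anal. Geom. \textbf{31} (2023).

\bibitem[An]{Anghel} N. Anghel, \emph{An abstract index theorem on non-compact Riemannian manifolds}, Houston J. Math. \textbf{19} (1993).

\bibitem[At]{Atiyah} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque \textbf{32--33} (1976).

\bibitem[BN]{BN} H. Bray and A. Neves, \emph{Classification of prime 3-manifolds with $\sigma$-invariant greater than $\mathbb{RP}^3$}, Ann. of Math. \textbf{159} (2004).

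\bibitem[Bu]{Bunke} U. Bunke, \emph{A K-theoretic relative index theorem and Callias-type Dirac operators}, Math. Ann. \textbf{303} (1995).

\bibitem[CTZ]{CTZ} B.-L. Chen, S.-H. Tang and X.-P. Zhu, \emph{Complete classification of compact four-manifolds with positive isotropic curvature}, J. Differential Geom. \textbf{91} (2012).

\bibitem[CG]{CG} E. Corrigan and P. Goddard, \emph{Construction of instanton and monopole solutions and reciprocity}, Ann. Physics \textbf{154} (1984).

\bibitem[Do]{Donaldson} S. K. Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. \textbf{18} (1983).

\bibitem[DK]{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[FS]{FS} R. Fintushel and R. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. \textbf{122} (1985).

\bibitem[FU]{FU} D. Freed and K. Uhlenbeck, \emph{Instantons and four-manifolds}, second ed., Springer, 1991.

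\bibitem[Fu]{Furuta} M. Furuta, \emph{$\ZZ_a$-invariant ${\rm{SU}}(2)$ instantons over the four sphere}, Geometry of low-dimensional manifolds 1, Cambridge University Press, 1990.

\bibitem[GrL]{GromovLawson} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES \textbf{58} (1983).

\bibitem[GKS]{GKS} M. Gursky, C. Kelleher and J. Streets, \emph{A conformally invariant gap theorem in Yang-Mills theory}, Comm. Math. Phys. \textbf{361} (2018).

\bibitem[GuL]{GL} M. Gursky and C. LeBrun, \emph{Yamabe invariants and spin$^c$ structures}, Geom. Funct. Anal. \textbf{8} (1998).

\bibitem[Ka]{Kato} Ma. Kato, \emph{Topology of Hopf surfaces}, J. Math. Soc. Japan \textbf{27} (1975); erratum, \textbf{41} (1989).

\bibitem[Ko]{Kobayashi} O. Kobayashi, \emph{Scalar curvature of a metric with unit volume}, Math. Ann. \textbf{279} (1987).

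\bibitem[Le1]{LeBrunJDG} C. LeBrun, \emph{Explicit self-dual metrics on $\CP_2 \# \cdots \# \CP_2$}, J. Differential Geom. \textbf{34} (1991).

\bibitem[Le2]{LeBrunCP2} C. LeBrun, \emph{Yamabe constants and the perturbed Seiberg-Witten equations}, Comm. Anal. Geom. \textbf{5} (1997).

\bibitem[Le3]{LeBrunKodaira} C. LeBrun, \emph{Kodaira dimension and the Yamabe problem}, Comm. Anal. Geom. \textbf{7} (1999).

\bibitem[Lo]{Loren} J. Loren, \emph{Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e-Einstein compactness}, arXiv:2610.18793.

\bibitem[MWYZ]{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, \emph{A Poincar\'e-Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.

\bibitem[Sc]{Schoen} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. \textbf{1365}, Springer, 1989.

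\bibitem[Vi]{V} J. Viaclovsky, \emph{Monopole metrics and the orbifold Yamabe problem}, Ann. Inst. Fourier \textbf{60} (2010).

\bibitem[Wi]{Witten} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981).

\end{thebibliography}
\end{document}
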